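\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{crl}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\fr}{\mathfrak}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\title{Multiplicity-free restrictions of Dolbeault cohomology\\
and the causal obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend Kobayashi's propagation theorem from holomorphic sections to
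Dolbeault cohomology on elliptic orbits. We apply it to his conjecture that
a Zuckerman module of symmetric type restricts without multiplicity to every
symmetric subgroup. We prove the conjecture, continuous spectrum included,
for the non-causal symmetric pairs of all seven series of real classical
groups.

We also show that the conjecture is false in general. For a non-compactly
causal pair, classical or exceptional, an infinite dimensional irreducible
unitary representation that is fixed by the two involutions never has a
multiplicity-free restriction. The two results together decide the
conjecture for $GL(n,\R)$, $GL(n,\HH)$, $O(p,q)$ and $Sp(p,q)$.
\end{abstract}

\noindent
\textit{Mathematics Subject Classifications} (2020):
Primary 22E46; Secondary 32M10, 14L24, 43A85.

\medskip\noindent
\textit{Key words}: multiplicity-free representation, branching law,
Dolbeault cohomology, visible action, causal symmetric space

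\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A unitary representation is \emph{multiplicity-free} if its commutant is
commutative. Its irreducible decomposition is then canonical, and this is
the situation in which one can hope for an explicit branching law. One would
therefore like to recognize such representations from geometry, before
decomposing them.

Kobayashi's propagation theorem \cite{Ko13} does this for spaces of
holomorphic sections. Its main hypothesis, \emph{visibility}, asks for an
anti-holomorphic map that preserves the orbits on the base. However, the
quantization of a general elliptic orbit $G/L$ of a real reductive group
lies in higher Dolbeault cohomology. It is the unitarization
$\overline{A_{\fr q}(\lambda)}$ of a Zuckerman module. The last section of
\cite{Ko13} asks for a propagation theorem in this setting, with the
following test case in view. A $\theta$-stable parabolic subalgebra
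$\fr q=\fr l+\fr u$ is \emph{of symmetric type} if $(\fr g,\fr l)$ is a
symmetric pair.

\begin{conj}[{Kobayashi \cite[Conjecture 4.2]{Ko11}}]
If $\fr q$ is of symmetric type and $(G,H)$ is a reductive symmetric pair,
then $\overline{A_{\fr q}(\lambda)}|_H$ is multiplicity-free for sufficiently
regular $\lambda$.
\end{conj}

The purpose of this paper is to prove such a propagation theorem, and to
show that the conjecture depends on the causal structure of $G/H$. Let
$\tau$ be the involution defining $H$, let $\theta$ be a Cartan involution
commuting with it, and put $K=G^\theta$ and $K_H=K\cap H$. The pair $(G,H)$
is \emph{causal} if $K_H$ fixes a non-zero vector of
$[\fr g,\fr g]^{-\tau}$. It is \emph{non-compactly causal} if this vector
can be taken in $\fr p=\fr g^{-\theta}$. For simple $G$, causality means
that $G/H$ carries an invariant field of proper convex cones \cite{HO}.

Table~\ref{tab} lists the classical symmetric pairs of the seven series of
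real classical groups. We always assume there that the complex Lie algebra
$[\fr g,\fr g]$ is simple. In each entry $H$ is the full fixed group of
$\tau$.

\begin{table}[ht]
\centering\small
\begin{tabular}{l|l|l|l}
$G$ & non-causal, $\tau$ inner & other non-causal & causal ($p,q\ge1$)\\ \hline
$GL(n,\R)$ & $GL\times GL$, $GL(\frac n2,\C)$ & $Sp(\frac n2,\R)$ & $O(p,q)$\\
$GL(n,\HH)$ & $GL\times GL$, $GL(n,\C)$ & $O^*(2n)$ & $Sp(p,q)$\\
$O(p,q)$ & $O\times O$, $U(\frac p2,\frac q2)$ & $GL(p,\R)$ & $O(p,\C)$\\
$Sp(p,q)$ & $Sp\times Sp$, $U(p,q)$ & $GL(p,\HH)$ & $Sp(p,\C)$\\ \hline
$U(p,q)$ & $U\times U$ & $Sp(p,\R)$, $O^*(2p)$ &
 $O(p,q)$, $Sp(\frac p2,\frac q2)$, $GL(p,\C)$\\
$Sp(n,\R)$ & $Sp\times Sp$, $U(p,q)$ & & $GL(n,\R)$, $Sp(\frac n2,\C)$\\
$O^*(2n)$ & $O^*\times O^*$, $U(p,q)$ & & $GL(\frac n2,\HH)$, $O(n,\C)$
\end{tabular}
\caption{The subgroups $H$. Here $n=p+q$, the products have arbitrary
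blocks, and an entry that involves $p$ alone requires $p=q$.}\label{tab}
\end{table}

\begin{thm}\label{thm:A}
The conjecture holds for all nineteen families of non-causal pairs in
Table~\ref{tab}, and for every $\fr q$ of symmetric type. Moreover, for
sufficiently regular $\lambda$, every unitary representation of $H$ that is
realized in the corresponding Dolbeault cohomology is multiplicity-free.
\end{thm}

The result in the opposite direction does not use any classification.

\begin{thm}\label{thm:B}
Let $G$ be a linear reductive group with simple Lie algebra, and let $(G,H)$
be a non-compactly causal pair such that $H$ meets every component of $G$.
Let $\pi$ be an infinite dimensional irreducible unitary representation of
$G$ with $\pi\circ\theta\simeq\pi\simeq\pi\circ\tau$. Then $\pi|_H$ is not
multiplicity-free.
\end{thm}

\begin{crl}\label{crl:C}
Let $(G,H)$ be any pair in the first four rows of Table~\ref{tab}, let
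$\fr q\ne\fr g$ be of symmetric type, and let $\lambda$ be sufficiently
regular. Then $\overline{A_{\fr q}(\lambda)}|_H$ is multiplicity-free if and
only if either $(G,H)$ is non-causal, or
$(G,H,L)=(O(p,p),\,O(p,\C),\,SO(2)\times O(p-2,p))$.
\end{crl}

For example, a sufficiently regular Speh representation of $GL(2n,\R)$ is
multiplicity-free on $GL(p,\R)\times GL(q,\R)$, on $GL(n,\C)$ and on
$Sp(n,\R)$, but not on any indefinite $O(p,q)$.

The propagation theorem is given in two forms. The first
(Theorem~\ref{thm:first}) replaces the reproducing kernel of \cite{Ko13} by
its leading term along the maximal compact subvariety of $G/L$. It reduces
the problem to invariant theory for the compact group $K_H$, and it is the
form that we use for Theorem~\ref{thm:A}. The second
(Theorem~\ref{thm:second}) has the three hypotheses of \cite{Ko13} together
with a dimension condition. That condition cannot be omitted, even when
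every orbit is preserved (Section~\ref{sec:example}).

The conjecture was known for compact $G$ and for scalar highest weight
modules \cite{Ko08}, and in the cases with explicit branching laws that are
collected in \cite[Section 4]{Ko11}. Y.~Oshima \cite{Os1} computed the
discretely decomposable branching laws, and Kobayashi \cite{Ko21} found the
discrete spectrum for the minimal elliptic orbits of $O(p,q)$. In general,
Kitagawa \cite{Ki} proved that the multiplicities are uniformly bounded.

Several ideas are taken from earlier work. The final step of the propagation
theorem is that of Faraut--Thomas \cite{FT} and \cite{Ko13}. The induction
in Lemma~\ref{lem:lead} parallels the Gaussian argument of Li--Xiao--Yu
\cite{LXY} and Ge \cite{Ge}. They combine it with trace identities to study
invariant distributions on complex isotropy representations. The
distribution vectors used for Theorem~\ref{thm:B} come from
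Gindikin--Kr\"otz--\'Olafsson \cite{GKO} and Frahm--Neeb--\'Olafsson
\cite{FNO}. Lemma~\ref{lem:local} is modelled on the locality of free fields
on de Sitter space \cite{BM}. The cases that we do not settle are described
in Section~\ref{sec:conc}.

\section{Elliptic orbits and propagation theorem}

This section states the two forms of the propagation theorem. They are
proved in Section~\ref{sec:proof}.

\subsection{Dolbeault cohomology and the conormal bundle}\label{sec:set}

Let $G$ be a linear reductive group with finitely many components, and let
$H$ be a closed $\theta$-stable subgroup with finitely many components.
German letters denote complexified Lie algebras, and the subscript $0$
denotes their real forms. We put $\fr p_H=\fr p\cap\fr h$ and write
$\langle\ ,\ \rangle$ for the trace form.

Let $\fr q$ be a $\theta$-stable parabolic subalgebra, $L=N_G(\fr q)$ and
$D=G/L$. A point $y\in D$ is a conjugate $\fr q_y=\fr l_y+\fr u_y$ of
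$\fr q$, and the holomorphic tangent space at $y$ is $\fr g/\fr q_y$. The
orbit $Y=K/(K\cap L)$ is a compact complex submanifold, of dimension $\nu$
say. Its conormal bundle is
\[
\Lambda=\{(y,\xi): y\in Y,\ \xi\in\fr u_y\cap\fr p\},
\]
which is projective over $\fr p$. Sections over $\Lambda$ are understood to
be algebraic.

Let $\mc W\to D$ be the holomorphic vector bundle attached to a finite
dimensional unitary representation of $L$. Let $\mc L$ be the line bundle
attached to a unitary character of $L$ that is trivial on
$\exp(\fr l_0\cap\fr p)$ and positive on the roots of $\fr g/\fr q$. With
$\Omega$ denoting the canonical bundle, we set
\[
\mc V_m=(\mc W\otimes\mc L^m)^*,\qquad
\mc E_m=(\mc W\otimes\mc L^m)|_Y\otimes\Omega_Y .
\]

\begin{fact}[\cite{Wo,HMSW,Os2,KV}]\label{fact:coh}
The space $H^\nu(D,\mc V_m)$ is a smooth admissible Fr\'echet representation
of $G$. Its $K$-finite continuous dual $V_m$ is the space of sections of the
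algebraic local cohomology sheaf of $\mc V_m^*\otimes\Omega_D$ along $Y$.
For large $m$ it is a unitarizable Zuckerman module, irreducible if the fiber
of $\mc W$ is irreducible.
\end{fact}

When $\mc W$ is a line bundle, the $V_m$ are the modules
$A_{\fr q}(\lambda)$, and ``sufficiently regular'' means that $m$ is large.
The local cohomology sheaf is filtered by the order of the pole. The graded
sheaf is $\mc E_m$ tensored with the symmetric algebra of the normal bundle.
By Serre vanishing on $\Lambda$ we obtain, for large $m$,
\begin{equation}\label{eq:gr}
\gr V_m=\Gamma(\Lambda,\mc E_m).
\end{equation}
Here $K$ preserves degrees, and $X\in\fr p$ acts as multiplication by the
function $\langle X,\xi\rangle$.

\subsection{Propagation theorem (first form)}

Let $\sigma$ be an involutive automorphism of $G$ that commutes with
$\theta$ and preserves $H$. We assume that
$\fr q_y\mapsto\overline{\sigma\fr q_y}$ preserves $Y$. It is then an
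anti-holomorphic involution of $D$ and of $\Lambda$, again denoted by
$\sigma$. We also assume that it lifts to isometric anti-holomorphic maps of
$\mc W$ and $\mc L$, compatible with $\sigma$ on $G$, whose squares are
scalars.

These data give a conjugate linear bijection $J$ of $V_m$ and a linear
involution
\[
\iota(v\otimes\overline w)=Jw\otimes\overline{Jv}
\]
of $V_m\otimes\overline{V_m}$. On the graded space
$\Gamma(\Lambda\times\overline\Lambda,\mc E_m\boxtimes\overline{\mc E_m})$,
the map $\iota$ exchanges the two variables and applies $\sigma$ to both.

Let $Z\subset\Lambda\times\overline\Lambda$ be the closed subscheme defined
by
\begin{equation}\label{eq:Z}
\langle X,\xi_1+\overline{\xi_2}\rangle=0\qquad(X\in\fr p_H).
\end{equation}
Let $Z^{ss}$ be the open subscheme on which some $K_H$-invariant section of
a positive power of $\mc L\boxtimes\overline{\mc L}$ is non-zero. These
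schemes are not assumed to be reduced.

\begin{thm}\label{thm:first}
Assume that, for all large $m$,
\begin{equation}\label{eq:hyp}
\iota f=f\ \text{on }Z^{ss}\quad\text{for every }
f\in\Gamma(\Lambda\times\overline\Lambda,
\mc E_m\boxtimes\overline{\mc E_m})^{K_H}.
\end{equation}
Then, for all large $m$, the unitarization of $V_m$ is multiplicity-free as
a representation of $H$. So is every unitary representation of $H$ that
embeds continuously in $H^\nu(D,\mc V_m)$.
\end{thm}

\subsection{Propagation theorem (second form)}

\begin{thm}\label{thm:second}
Suppose that $Y$ is connected, and that the following conditions hold for
all $x$ in some $H$-stable open subset $D'$ of $D$ that meets $Y$.
\begin{itemize}
\item[] {\upshape(Base space)} $\sigma x=hx$ for some $h\in H$.
\item[] {\upshape(Fiber)} $\mc W_x$ is a sum of inequivalent irreducible
$H_x$-modules $\mc W_x^{(i)}$.
\item[] {\upshape(Compatibility)} $\sigma\mc W_x^{(i)}=h\mc W_x^{(i)}$ for
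all $i$.
\end{itemize}
Suppose in addition that
\begin{equation}\label{eq:dim}
\dim_\C\{(y_1,y_2,X)\in Y\times\overline Y\times\fr p_H:
0\ne X\in\fr q_{y_1}\cap\overline{\fr q_{y_2}}\}<2\nu .
\end{equation}
Then the conclusion of Theorem~\ref{thm:first} holds.
\end{thm}

\begin{rem}
The set in \eqref{eq:dim} is empty if $H$ is compact. It is also empty if
$D$ fibers holomorphically over a Hermitian symmetric space $G/K$. So no
such condition is needed for the holomorphic discrete series.
\end{rem}

\subsection{Visibility alone is not enough}\label{sec:example}

Let $(G,H)=(SL(2,\C),SL(2,\R))$, and let $L$ be the diagonal torus. Then $D$
is the set of ordered pairs of distinct points of $\mathbb P^1(\C)$. The map
$\sigma(a,b)=(-\overline a,-\overline b)$ is anti-holomorphic for the complex
structure of Section~\ref{sec:set}, and it lifts to $\mc L$.

This map preserves every $H$-orbit. Indeed, an orbit is determined by the
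position of $a$ and $b$ relative to the real circle and, when both lie off
the circle, by one hyperbolic distance. Nevertheless the restriction to $H$
is not multiplicity-free, by Theorem~\ref{thm:B}. In this example the two
sides of \eqref{eq:dim} are both equal to $2$.

\section{Proof of Theorems~\ref{thm:first} and \ref{thm:second}}
\label{sec:proof}

\subsection{Leading terms}

Put $\mc F_m=\mc E_m\boxtimes\overline{\mc E_m}$, and give
$M=V_m\otimes\overline{V_m}$ the tensor product filtration.

\begin{lem}\label{lem:lead}
Assume \eqref{eq:hyp}. For large $m$, every $(\fr h,K_H)$-invariant linear
form on $M$ is $\iota$-invariant.
\end{lem}

\begin{proof}
By \eqref{eq:gr}, an element $X\in\fr p_H$ acts on $\gr M$ as multiplication
by the function in \eqref{eq:Z}. Serre vanishing therefore gives
$\gr M/\fr p_H\gr M=\Gamma(Z,\mc F_m)$ for large $m$.

The module $\bigoplus_{m\ge0}\Gamma(Z,\mc F_m)^{K_H}$ is finitely generated
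over the finitely generated algebra
$\bigoplus_{m\ge0}\Gamma(Z,(\mc L\boxtimes\overline{\mc L})^m)^{K_H}$. The
submodule of sections that vanish on $Z^{ss}$ is killed by a power of the
ideal of positive degree, so it lies in finitely many degrees $m$. Hence
\eqref{eq:hyp} shows that $\iota$ is the identity on
$(\gr M/\fr p_H\gr M)^{K_H}$ for large $m$.

Let $B$ be an invariant form and put $B^-=B-B\circ\iota$. Suppose that $B^-$
vanishes on the filtration step $M_{k-1}$. It then defines a $K_H$-invariant
form on $\gr_kM/\fr p_H\gr_{k-1}M$. This form is determined by its values on
$K_H$-invariant vectors, and it changes sign under $\iota$. So it is zero,
and $B^-=0$ by induction on $k$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:first}}

Let $\mc H$ be a unitary representation of $H$, and let
$\phi:V_m\to\mc H^\infty$ be an $(\fr h,K_H)$-map whose image is dense in
$\mc H$. For $A\in\End_H(\mc H)$, Lemma~\ref{lem:lead} gives
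\[
(A\phi v,\phi w)=(A\phi Jw,\phi Jv)\qquad(v,w\in V_m).
\]
Taking $A=1$, we see that $J$ induces an anti-unitary operator on $\mc H$.
The identity then reads $A=J^{-1}A^*J$. The right side reverses products, so
$\End_H(\mc H)$ is commutative.

This applies to the unitarization of $V_m$. It also applies to the dual of
any unitary representation embedded in $H^\nu(D,\mc V_m)$. Indeed, the
elements of $V_m$ separate points and restrict to weakly smooth, hence
smooth, vectors of that dual. \qed

\subsection{Proof of Theorem~\ref{thm:second}}

\noindent\textbf{Step 1} ($Z$ is reduced and irreducible).
Over a point $(y_1,y_2)$ the equations \eqref{eq:Z} are linear, and their
corank is $\dim(\fr p_H\cap\fr q_{y_1}\cap\overline{\fr q_{y_2}})$. Let
$Z_0$ be the part of $Z$ where the corank is zero. It is a vector bundle over
an open subset of $Y\times\overline Y$. By \eqref{eq:dim}, its complement has
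dimension less than $2\dim\Lambda-\dim\fr p_H$, while every component of $Z$
has at least that dimension. So $Z$ is an irreducible, generically reduced
local complete intersection. In particular it is reduced.

\smallskip\noindent\textbf{Step 2} (from $H$ to $K_H$).
For $p=(y,\xi)\in\Lambda$ put $X=\xi+\overline\xi$ and $x(p)=e^Xy$. By
Mostow's decomposition \cite{Mo}, $p\mapsto x(p)$ is a diffeomorphism of
$\Lambda$ onto $D$. It commutes with $K$ and with $\sigma$. Let
$\Lambda_0=\{p:(p,p)\in Z_0\}$. We claim:
\begin{equation}\label{eq:perp}
\text{if $p,p'\in\Lambda_0$, $h\in H$ and $hx(p')=x(p)$, then $h\in K_H$.}
\end{equation}

Let $o$ be the origin of $G/K$. Attach to $x=gL$ the totally geodesic
submanifold $F_x=gLo$. For $p\in\Lambda_0$, the vector $X$ is orthogonal to
$\fr p_H$ and to $\fr l_y$. So the segment from $o$ to $e^Xo$ is a common
perpendicular of $Ho$ and $F_{x(p)}$. Under the hypothesis of
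\eqref{eq:perp}, another common perpendicular starts at $ho=e^Wo$, where
$W\in\fr p_H\cap\fr g_0$. Two common perpendiculars bound a flat rectangle,
possibly degenerate. Hence $[W,X]=0$ and $W\in\fr l_y$. But
$\fr p_H\cap\fr l_y=0$ on $\Lambda_0$, so $W=0$. This proves \eqref{eq:perp}.

\smallskip\noindent\textbf{Step 3}.
Let $f$ be an invariant section of $\mc F_m$, and let $p\in\Lambda_0$ with
$x=x(p)\in D'$. By means of $e^X$ we regard $f(p,p)$ as an endomorphism of
$\mc W_x$. By \eqref{eq:perp} it commutes with $H_x$, so it acts on each
$\mc W_x^{(i)}$ by a scalar $c_i$. Again by \eqref{eq:perp}, the element $h$
with $\sigma x=hx$ lies in $K_H$. At $(\sigma p,\sigma p)$, therefore, $f$
acts by $c_i$ on $h\mc W_x^{(i)}$, and $\iota f$ acts by $c_i$ on
$\sigma\mc W_x^{(i)}$. The two values agree.

These points form an open subset of the real locus of the smooth variety
$Z_0$. The subset is not empty because $D'$ meets $Y$. It is thus Zariski
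dense, and Step 1 gives \eqref{eq:hyp}. \qed

\section{Proof of Theorem~\ref{thm:A} for Grassmannians}\label{sec:grass}

For the groups in Table~\ref{tab}, a proper parabolic subalgebra of symmetric
type is the stabilizer of a subspace (type $A$), of a Lagrangian subspace
(types $C$, $D$), or of an isotropic line (types $B$, $D$). This section
treats the first two cases.

In all three cases, the unitary characters of $L$ modulo those of $G$ form an
infinite cyclic group. Twisting by a character of $G$ does not affect
multiplicities. We may therefore take $\mc W$ trivial and $\mc L$ the
positive generator, and our task is to verify \eqref{eq:hyp}.

\subsection{A matrix model}\label{sec:model}

Let $E$ be a Hermitian vector space with a symmetric or alternating form
$\beta$ whose Gram matrix is unitary. We write $x^\dagger$ for the Hermitian
adjoint and $x^*$ for the $\beta$-adjoint. Each pair in the table has the
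form
\[
G=\{x\in GL(E):x^*x=1,\ xd=dx,\ x^\dagger jx=j\},\qquad
\theta=\Ad j,\quad\tau=\Ad t .
\]
Here $d,j,t$ are Hermitian involutions. Any two of them commute or
anticommute, and each is self-adjoint or skew for $\beta$. In types $B,C,D$
we have $d=1$. In type $A$ we have $E=E_1\oplus E_1^*$, the form $\beta$ is
hyperbolic of either symmetry, and $d$ is $1$ on $E_1$ and $-1$ on $E_1^*$.

We are free to multiply $j$ or $t$ by $d$ and a scalar. For the non-causal
pairs we can then arrange one of the following.
\begin{itemize}
\item[(I)] ($\tau$ inner) $t$ commutes with $d$ and $j$.
\item[(II)] ($H=GL(p,\R)$, $GL(p,\HH)$) $d=1$, $jt=-tj$, $t^*=-t$ and $j^*=j$.
\item[(III)] (the other four families) $dt=-td$, $jt=tj$, $t^*=-t$ and
$(dj)^*=dj$.
\end{itemize}
The signs in (II) and (III) are where non-causality enters. In (III) the
symmetry of $\beta$ is chosen so that $t^*=-t$. If any of the other signs
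were reversed, one of $j,jt,dj,djt$ would be a non-central $K_H$-fixed
element of $\fr g^{-\tau}$.

There is an orthonormal basis in which $d,j,t$ and $\beta$ are real. If the
three involutions commute, take standard bases of their joint eigenspaces.
Otherwise, first split off a tensor factor $\C^2$ on which an anticommuting
pair acts by real Pauli matrices. Let $x^T$ be the transpose in this basis,
and put $\sigma(x)=(x^T)^{-1}$.

The variety $Y$ consists of the Lagrangian subspaces $y\subset E$ that are
stable under $d$ and $j$ and have a prescribed character under the group they
generate. In type $A$ we have $y=y_1\oplus(E_1/y_1)^*$. Further,
\[
\Lambda=\{(y,\xi)\in Y\times\fr p:\xi E\subset y,\ \xi y=0\},\qquad
\mc L|_Y=\det(y\cap E^d)^{-1}.
\]
On $Y$, the map $\sigma$ is complex conjugation in our basis. It lifts to
$\mc L|_Y$, and hence to $\mc L$ by equivariance.

For $(y_2,\xi_2)\in\overline\Lambda$ we use the holomorphic coordinates
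$y'=y_2^\perp$ (the Hermitian complement) and $\xi'=\xi_2^\dagger$. Then $y'$
is a Lagrangian subspace stable under $d$ and $j$, and $\xi'\in\fr p$
satisfies $\xi'E\subset y'$ and $\xi'y'=0$. The scheme $Z$ is defined by the
matrix equation
\begin{equation}\label{eq:anti}
t(\xi+\xi')+(\xi+\xi')t=0 .
\end{equation}
If ${}^\circ$ denotes the annihilator for the form $v^Tw$, then
\begin{equation}\label{eq:iota}
\iota(y,\xi,y',\xi')=(y'^{\circ},-\xi'^T,y^\circ,-\xi^T).
\end{equation}

\subsection{Affine charts}

For $z\in\C\setminus\{0,\pm1\}$ put $g=1+zt$. Let $Z_g\subset Z$ be the open
subscheme on which
\[
E=y\oplus gy'=y\oplus g^{-1}y' .
\]
It is stable under $\iota$ and under the complexification $K_{H,\C}$. Put
$\eta=\xi+g\xi'g^{-1}$. Since $t\xi'+\xi't$ commutes with $g$, equation
\eqref{eq:anti} says that $\eta t=-t\eta$.

\begin{lem}\label{lem:cover}
The charts $Z_g$ cover $Z^{ss}$.
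\end{lem}

\begin{proof}
Lift a semistable point to $(\omega,\xi,\xi')$, where
$0\ne\omega\in\det y\otimes\det y'\otimes(\det E)^{-1}$. Some invariant
polynomial, homogeneous of positive degree in $\omega$, is a non-zero
constant on the closure of its $K_{H,\C}$-orbit. Hence the Kempf--Ness
function $\log\|\omega\|^2+\|\xi\|^2+\|\xi'\|^2$ attains a minimum on that
closure. The charts are open and invariant, so it suffices to treat the
minimum point. There the matrix
\[
\Phi=P_y+P_{y'}-1+[\xi,\xi^\dagger]+[\xi',\xi'^\dagger]\in\fr k
\]
is orthogonal to $\fr k\cap\fr h$, that is, $\Phi+t\Phi t=0$. Here $P_U$
denotes the orthogonal projection onto $U$.

Suppose that $I=y\cap gy'\ne0$, and put $U=I+tI$. The operator $\eta$ kills
$I$, and therefore kills $U$. So $\xi$ and $-g\xi'g^{-1}$ agree on $U$ and
map it into $I$. Thus $U$ is stable under $t,\xi,\xi'$. It follows that
$\tr(P_U[\xi,\xi^\dagger])=\|P_U\xi(1-P_U)\|^2\ge0$, and similarly for
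$\xi'$. Since $I\subset U\cap y$ and $g^{-1}I\subset U\cap y'$, we get
\[
0=\tr(P_U\Phi)\ge\tr(P_UP_y)+\tr(P_UP_{y'})-\dim U\ge2\dim I-\dim U\ge0 .
\]
Hence $U=I\oplus tI$, $P_UP_y=P_I$ and $P_UP_{y'}=P_{g^{-1}I}$.

So $U$ is a module over the semisimple algebra generated by $P_y,P_{y'},t$.
Choose a simple submodule $U_0$ with $I_0=P_yU_0\ne0$. Then
$P_{y'}U_0=g^{-1}I_0$ and $I_0\cap tI_0=0$. These two relations determine
$z$ from the isomorphism class of $U_0$. Consequently $y\cap gy'=0$ for all
but finitely many $z$. Since $g^{-1}$ is proportional to $1-zt$, the lemma
follows.
\end{proof}

\subsection{The algebra of a chart}

The identities below hold for matrices with entries in $\mc O(Z_g)$. Let $e$
and $\tilde e$ be the projections onto $y$ along $gy'$ and along $g^{-1}y'$,
and put $s=2e-1$. Then
\begin{equation}\label{eq:rel}
s^2=t^2=1,\qquad\eta s=-s\eta,\qquad\eta t=-t\eta .
\end{equation}
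The elements
\[
\alpha=\tfrac12(st+ts)=et+te-t,\qquad\delta=1+z^2+2z\alpha
\]
commute with $s,t,\eta$. We have $eg^2e=\delta e$ and
$(1-e)(1-zt)^2(1-e)=\delta(1-e)$. The condition $E=y\oplus g^{-1}y'$
therefore makes $\delta$ invertible.

Let $\mc R$ be the $\C$-algebra generated by $s,t,\eta,\delta^{-1}$. It is
spanned by the elements
\begin{equation}\label{eq:mono}
r=\delta^{-n}\eta^kw,\qquad w\text{ a word in }s,t .
\end{equation}
Put $\tilde\alpha=\tilde et+t\tilde e-t$. Direct computation gives
\begin{gather*}
\xi=e\eta,\qquad\xi'=g^{-1}(1-e)\eta g,\qquad\tilde e=\delta^{-1}eg^2,\\
\tilde\alpha=\delta^{-1}\bigl((1+z^2)\alpha+2z\bigr),\qquad
1+z^2-2z\tilde\alpha=(1-z^2)^2\delta^{-1}.
\end{gather*}

Let $\gamma\in\{1,d,j,dj\}$. Conjugation by $\gamma$ fixes $(e,\alpha)$ if
$\gamma t=t\gamma$, and sends it to $(\tilde e,-\tilde\alpha)$ otherwise.
The adjoint $*$ sends $(e,\alpha)$ to $(1-e,\alpha)$ if $t^*=-t$, and to
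$(1-\tilde e,-\tilde\alpha)$ otherwise. Both operations multiply
$t,\xi,\xi'$ by signs. So both preserve $\mc R$.

\begin{lem}\label{lem:gen}
The algebra $\mc O(Z_g)^{K_H}$ is generated by the functions $\tr(\gamma r)$
with $\gamma\in\{1,d,j,dj\}$ and $r\in\mc R$.
\end{lem}

\begin{proof}
The matrices $(e,\tilde e,\xi,\xi')$ give a closed embedding of $Z_g$ into
$\End(E)^4$. The group $K_{H,\C}$ is the stabilizer of $(d,j,t)$ in the
isometry group of $\beta$. The orbit of this Hermitian triple is closed. By
reductivity, every invariant function on $Z_g$ is therefore the restriction
of an invariant of seven matrices under the isometry group. By Procesi's
theorem \cite{Pr}, such invariants are generated by traces of words in the
matrices and their adjoints. Each word restricts to some $\gamma r$.
\end{proof}

\subsection{Symmetry of the traces}

\begin{prop}\label{prop:trace}
The involution $\iota$ is the identity on $\mc O(Z_g)^{K_H}$.
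\end{prop}

\begin{proof}
By Lemma~\ref{lem:gen}, it suffices to consider $\tr(\gamma r)$ with $r$ as
in \eqref{eq:mono}.

\smallskip\noindent\textbf{Case 1} ($\gamma t=t\gamma$).
Suppose first that $\gamma^T=-\gamma$. Then we are in (I), with
$\gamma=dj=-jd$. The trace vanishes, because $d$ commutes with $\mc R$ and
anticommutes with $\gamma$.

Now let $\gamma^T=\gamma$. By \eqref{eq:iota}, $\iota$ replaces $s$ by
$gs^Tg^{-1}$ and $\eta$ by $-g\eta^Tg^{-1}$. Since $\gamma$ commutes with $s$
and $t$, transposition gives
\[
\iota\tr(\gamma\delta^{-n}\eta^kw)=\tr(\gamma\delta^{-n}(-\eta)^kw^{-1}).
\]
Let $u=t$ if $w$ has even length, and $u=w$ otherwise. Conjugation by $u$
fixes $\gamma$ and $\delta$, negates $\eta$, and inverts $w$. So the right
side equals $\tr(\gamma r)$.

\smallskip\noindent\textbf{Case 2} ($\gamma t=-t\gamma$ and $\gamma\ne d$).
By (II) and (III), we have $\gamma^*=\gamma$, and $s,t,\eta$ are skew.
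By \eqref{eq:rel}, $r^*=trt$ if $w$ has even length, and $r^*=-r$ otherwise.
In both cases $\tr(\gamma r)=\tr(\gamma r^*)=-\tr(\gamma r)$, so the trace
vanishes.

\smallskip\noindent\textbf{Case 3} ($\gamma=d$ and $dt=-td$).
We show that $\phi(r)=\tr(dr)$ is a constant. Regard $\phi$ as a linear map
on the abstract algebra defined by \eqref{eq:rel}, with $\delta$ inverted.
The central elements
\[
\alpha+\tilde\alpha=2\delta^{-1}(z\alpha+1)(\alpha+z),\qquad
t\xi+\xi t=\tfrac12(ts-st)\eta
\]
anticommute with $d$. Hence $\phi$ kills the ideal that they generate. Modulo
this ideal, $(ts-st)^2=4(\alpha^2-1)$ is invertible, and so $\eta=0$. The
quotient is therefore $M_2(\C)\times M_2(\C)$, with $\alpha=-1/z$ on the
first factor and $\alpha=-z$ on the second.

In each simple module consider the lines $l=\operatorname{im}e$ and
$l'=g^{-1}\ker e$. In the first module $ege=0$, so $l'=l$. In the second
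$egte=0$, so $l'=tl$. Let $d_0$ act in both modules by $1$ on $l$ and by $-1$
on $tl$. Then $d_0td_0=-t$ and $d_0ed_0=\tilde e$, just as for $d$. It
follows that $r\mapsto\phi(d_0r)$ is a trace on the quotient. Thus
\[
\phi(r)=n_1\tr_1(d_0r)+n_2\tr_2(d_0r)
\]
for some $n_1,n_2\in\mc O(Z_g)$, where $\tr_1,\tr_2$ are the two matrix
traces. Taking $r=e$ and $r=g^{-1}(1-e)g$, we obtain $n_1+n_2=\tr(d|_y)$ and
$n_1-n_2=\tr(d|_{y'})$. Both are constants.
\end{proof}

\subsection{Verification of the condition (\ref{eq:hyp})}

Let $E'$ be $E$, or an eigenspace of $d$ or $j$, or a joint eigenspace, and
assume that $tE'=E'$. Up to a character of $K$, the bundle $\mc E_m$ is a
product of powers of the bundles $\det(y\cap E')$. In (I) this holds for
every homogeneous line bundle on $Y$. In (II) and (III), $Y$ is either a
single Grassmannian, or a product of two Grassmannians in spaces of equal
dimension. So $\Omega_Y$ is a power of $\mc L|_Y$, and we may take $E'=E$ in
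(II) and $E'=E^j$ in (III).

Let $(v_a)$ and $(w_b)$ be bases of $y\cap E'$ and $y_2\cap E'$. The
determinant of the Hermitian products $(g^{-1}v_a,w_b)$ is a $K_H$-invariant
section of $\det(y\cap E')^{-1}\boxtimes\overline{\det(y_2\cap E')}^{-1}$. It
has no zero on $Z_g$, and it is fixed by $\iota$ because $g^T=g$. Characters
of $K$ cancel in $\mc E_m\boxtimes\overline{\mc E_m}$, and so does the
unimodular constant in the choice of a lift of $\sigma$.

Hence $\mc E_m\boxtimes\overline{\mc E_m}$ has a trivialization over $Z_g$
that is invariant under $K_H$ and $\iota$. Now \eqref{eq:hyp} follows from
Proposition~\ref{prop:trace} and Lemma~\ref{lem:cover}. \qed

\section{Proof of Theorem~\ref{thm:A} for quadrics}\label{sec:quad}

In this section $\fr q$ is the stabilizer of an isotropic line. We also treat
the exceptional triple of Corollary~\ref{crl:C}.

\subsection{The group $O(p,q)$}\label{sec:opq}

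We may assume that the line is spanned by $v\in\C^p$ with $v\cdot v=0$. Then
$\xi=v\otimes w$ with $w\in\C^q$. On $\overline\Lambda$ we use the
coordinates $(v',w')=(\overline{v_2},-\overline{w_2})$. Give a monomial the
weight $(\deg_v-\deg_w,\deg_{v'}-\deg_{w'})$.

For large $m$, the sections of $\mc E_m\boxtimes\overline{\mc E_m}$ are the
polynomials of weight $(a,a)$, where $a=m+2-p>0$, taken modulo $v\cdot v$ and
$v'\cdot v'$. By the first fundamental theorem, the $K_H$-invariants are
generated by scalar products. Each relation below is obtained by contracting
the equations of $Z$ with two vectors. The subscripts $\pm$ denote components
in the eigenspaces of $t$.

\smallskip\noindent\textbf{Case 1} ($H=O\times O$).
Take $\sigma=\theta$. Then $\iota$ exchanges primed and unprimed variables,
and $Z$ is given by $v_\pm\otimes w_\pm=v'_\pm\otimes w'_\pm$. The generators
are
\[
A=v_+\cdot v_+=-v_-\cdot v_-,\quad B_\pm=w_\pm\cdot w_\pm,\quad
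P_\pm=v_\pm\cdot v'_\pm,\quad Q_\pm=w_\pm\cdot w'_\pm,
\]
together with $A'$ and $B'_\pm$. On $Z$ we have
\[
AB_\pm=A'B'_\pm=\pm P_\pm Q_\pm,\qquad
P_\pm B_\pm=\pm A'Q_\pm,\qquad P_\pm B'_\pm=\pm AQ_\pm .
\]
A monomial of weight $(a,a)$ is therefore, up to sign, a product of factors
$P_\pm$, $Q_\pm$, $AA'$, $B_\pm B'_\pm$ and $B_\pm B'_\mp$. At least one
factor is $P_+$, $P_-$ or $AA'$. All these factors are fixed by $\iota$,
except that $B_+B'_-$ and $B_-B'_+$ are exchanged. By the relations, their
difference is killed by each of $P_+$, $P_-$ and $AA'$. So \eqref{eq:hyp}
holds.

\smallskip\noindent\textbf{Case 2} ($H=U(p/2,q/2)$).
Let $\sigma$ be the product of $\theta$ and the inner automorphism given by
complex conjugation of $\C^{p/2,q/2}$. Then $\iota$ exchanges the primes and
the signs, and $Z$ is given by $v_\pm\otimes w_\mp=v'_\pm\otimes w'_\mp$. The
generators $P_\pm=v_\pm\cdot v'_\mp$ and $w_\pm\cdot w'_\mp$ are fixed by
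$\iota$. The remaining generators, $w_+\cdot w_-$ and $w'_+\cdot w'_-$, are
killed by both $P_+$ and $P_-$. Every monomial of weight $(a,a)$ contains
$P_+$ or $P_-$, so \eqref{eq:hyp} holds.

\smallskip\noindent\textbf{Case 3} ($H=GL(p,\R)$ or $O(p,\C)$).
Here $K_H=O(p)$ acts diagonally. For the first group take $\sigma=\theta$
and $\varepsilon=1$. For the second take $\sigma=\mathrm{id}$ and
$\varepsilon=-1$, and change the sign of $w'$. Then $\iota$ exchanges the
primes, and $Z$ is given by
\[
vw^T+\varepsilon wv^T=\varepsilon v'w'^T+w'v'^T .
\]
The generators are $P=v\cdot v'$, $Q=w\cdot w'$, $B=w\cdot w$, $C=v\cdot w$
and $N=v\cdot w'$, together with $B',C',N'$. Every monomial of weight $(a,a)$
contains $P$, so $P$ is invertible on $Z^{ss}$. The relations
\[
PC=PC',\qquad PB'=(C-\varepsilon C')N,\qquad PB=(C'-\varepsilon C)N'
\]
eliminate $C',B,B'$ there. In a monomial of weight $(a,a)$ in
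$P^{\pm1},Q,C,N,N'$, the exponents of $N$ and $N'$ are equal. So
\eqref{eq:hyp} holds.

\subsection{The group $O^*(2n)$}

We take $\sigma$ as in Section~\ref{sec:model}. Here $K=U(F)$ and
$K_H=U(F_+)\times U(F_-)$, where $F=F_+\oplus F_-$. We may assume that
$\xi=v\wedge w$ with $v,w\in F$. Up to a character of $K$, the space
$\gr V_m$ consists of the $SL_2$-highest weight vectors of one fixed weight
in $\C[F\otimes\C^2]$.

Since $\xi_1\in\bigwedge^2F$ and $\overline{\xi_2}\in\bigwedge^2F^*$, the
equations \eqref{eq:Z} separate. In the notation of Lemma~\ref{lem:lead} we
get $\gr M/\fr p_H\gr M=N\otimes\overline N$, where $N$ is the corresponding
space of highest weight vectors in $\C[F\otimes\C^2]/I$. The ideal $I$ is as
follows.

For $H=O^*\times O^*$, it is generated by the entries of $v_\pm\wedge w_\pm$.
The quotient is
$\bigoplus_{k,l}S^kF_+^*\otimes S^lF_-^*\otimes S^k\C^2\otimes S^l\C^2$. By
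the Clebsch--Gordan formula, $N$ is multiplicity-free under $K_H$.

For $H=U(p,q)$, it is generated by the entries of
$v_+\otimes w_--w_+\otimes v_-$. The quotient is the space of pluriharmonic
polynomials of Kashiwara--Vergne \cite{KaV}. In it, the multiplicity space of
each $K_H$-type is irreducible under $GL_2$, hence under $SL_2$. Again $N$ is
multiplicity-free.

As $\sigma$ is complex conjugation on $K_H$, the map $J$ preserves each
irreducible summand of $N$ and is anti-unitary on it. So $\iota$ is the
identity on $(N\otimes\overline N)^{K_H}$, which gives \eqref{eq:hyp}. This
completes the proof of Theorem~\ref{thm:A}. \qed

\section{Proof of Theorem~\ref{thm:B}}

The idea is to construct a subspace of $\pi\oplus\pi$ that is stable under
the future of the causal structure, but not under its past. If $\pi|_H$ were
multiplicity-free, no $H$-stable subspace could distinguish the two.

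\subsection{The causal semigroup and boundary values}

We use two known results. The first is the structure theory of non-compactly
causal pairs, including Olshanski's semigroup.

\begin{fact}[{\cite[Chapters 3--5]{HO}}]\label{fact:causal}
There is a $K_H$-fixed element $h\in\fr p_0^{-\tau}$ such that $\ad h$ has
eigenvalues $0,\pm1$ and $\tau\theta=e^{i\pi\ad h}$ on $\fr g$. Let
$\fr a_0\ni h$ be maximal abelian in $\fr p_0$, and put $A=\exp\fr a_0$.
There is an $H$-stable open convex cone $C\subset\fr g_0^{-\tau}$ such that
$S=H\exp C$ is an open subsemigroup of $G$ contained in $HAH$.
\end{fact}

In particular $HSH=S$, $\tau S=S^{-1}$, and $1$ lies in the closure of $S$.
Let $\mc H$ be the Hilbert space of $\pi$.

\begin{fact}[Kr\"otz--Stanton \cite{KS}, Simon \cite{Si}]\label{fact:KS}
For a $K$-finite vector $u$, the function $u_z=\pi(e^{zh})u$ extends
holomorphically, with values in $\mc H$, to the strip
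$|\operatorname{Im}z|<\pi/2$. As $z$ tends to $\pm i\pi/2$ along the
imaginary axis, it converges weakly in the space $\mc H^{-\infty}$ of
distribution vectors.
\end{fact}

By hypothesis there are unitary operators $U$ and $M$ that implement $\tau$
and $\tau\theta$. We normalize $M$ so that $M^2=1$. It is then self-adjoint,
and it commutes with $\pi(A)$ and $\pi(K_H)$. Fix a non-zero finite
dimensional subspace $F\subset\mc H$ that is stable under $K$ and $M$. For
$u\in F$ put
\[
\ell_u=u_{i\pi/2},\qquad\ell'_u=(Mu)_{-i\pi/2}.
\]

Let $\mathbf c=e^{(i\pi/2)\ad h}$. Then
$\mathbf c^2=\mathbf c^{-2}=\tau\theta$ and $\mathbf c^{-1}\fr h=\fr k$. From
$Xu_z=((e^{-z\ad h}X)u)_z$ we obtain
\[
X\ell_u=\ell_{(\mathbf c^{-1}X)u},\qquad
X\ell'_u=\ell'_{(\mathbf c^{-1}X)u}\qquad(X\in\fr h).
\]
Both $\ell$ and $\ell'$ also commute with $K_H$. By integration, for each
$x\in H$ there is $\rho(x)\in GL(F)$ such that
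\begin{equation}\label{eq:equiv}
\pi(x)\ell_u=\ell_{\rho(x)u},\qquad\pi(x)\ell'_u=\ell'_{\rho(x)u}.
\end{equation}

\begin{lem}\label{lem:indep}
The maps $\ell,\ell':F\to\mc H^{-\infty}$ are linearly independent.
\end{lem}

\begin{proof}
Take $0\ne u\in F$ with $Mu=\pm u$, and write
$(\pi(e^{bh})u,u)=\int e^{ibx}d\mu(x)$ for $b\in\R$. By Fact~\ref{fact:KS},
the function $e^{c|x|}$ is $\mu$-integrable for every $c<\pi$. Pairing
$\ell_u$ and $\ell'_u$ with $\pi(e^{-bh})u$ gives the Fourier transforms of
$e^{-\pi x/2}\mu$ and $\pm e^{\pi x/2}\mu$. If these measures were
proportional, $\mu$ would be a point mass. This contradicts the vanishing of
matrix coefficients at infinity \cite{HM}.
\end{proof}

\subsection{Vanishing on the future}

\begin{lem}\label{lem:local}
For $u,w\in F$, the distribution
\[
\Theta_{u,w}(g)=(\pi(g)\ell_u,\ell'_w)-(\pi(g)\ell'_u,\ell_w)
\]
on $G$ vanishes on $S$.
\end{lem}

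\begin{proof}
Let $a\in A$. The matrix coefficient $\varphi_{u,w}(g)=(\pi(g)u,w)$ extends
holomorphically to a complex neighborhood of $a$. Since $a$ commutes with
$h$, the element $e^{-zh}ge^{zh}$ stays in this neighborhood for all
$|z|\le2$, provided that $g$ is close to $a$. By analytic continuation from
real $z$, we have
\[
(\pi(g)u_z,w_{\overline z})=\varphi_{u,w}(e^{-zh}ge^{zh})
\qquad(|z|<2,\ |\operatorname{Im}z|<\pi/2).
\]
Let $z$ tend to $\pm i\pi/2$. The left side converges as a distribution in
$g$ by Fact~\ref{fact:KS}, and the right side converges uniformly near $a$.
Hence $\Theta_{u,w}$ is an analytic function near $a$, and
\[
\Theta_{u,w}(a)=(\pi(a)u,Mw)-(\pi(a)Mu,w)=0 .
\]
By \eqref{eq:equiv}, the family of all $\Theta_{u,w}$ is stable under left
and right translation by $H$. So each of them is analytic near $HAH$ and
vanishes on $HAH$. This set contains the open set $S$.
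\end{proof}

\subsection{End of the proof}

Let $\mc K\subset\mc H\oplus\mc H$ be the closed span of the vectors
\[
(\pi(f)\ell_u,\ \pi(f)\ell'_u)\qquad(f\in C_c^\infty(S),\ u\in F).
\]
It is stable under $H$ and under $S$. By Lemma~\ref{lem:local} and the
inclusion $SS\subset S$, it is orthogonal to the vectors
\[
(\pi(f)\ell'_w,\ -\pi(f)\ell_w)\qquad(f\in C_c^\infty(S^{-1}),\ w\in F).
\]
The set $S^{-1}$ supports an approximate identity, so these vectors are not
all zero. Thus $\mc K\ne\mc H\oplus\mc H$.

Suppose that the commutant $\pi(H)'$ is commutative. It contains $U$, so $U$
lies in the bicommutant $\pi(H)''$. Therefore $U\oplus U$ preserves every
closed $H$-stable subspace, and in particular it preserves $\mc K$. It
follows that $\mc K$ is stable under $\tau S=S^{-1}$. It is then stable under
the group generated by $S$, which is $G$.

By Schur's lemma, $\mc K=\mc H\otimes l$ for a proper subspace
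$l\subset\C^2$. Letting $f$ run through an approximate identity supported in
$S$, we find that $\ell$ and $\ell'$ are linearly dependent. This contradicts
Lemma~\ref{lem:indep}. \qed

\subsection{Proof of Corollary~\ref{crl:C}}

The multiplicity-free cases are given by Theorem~\ref{thm:A} and by Case 3 of
Section~\ref{sec:opq}. In the remaining cases we may again take $\mc W$
trivial. The algebra $\fr g_0^{\tau\theta}$ is the Levi part of a real
parabolic subalgebra with abelian nilradical, and $K_H$ fixes its grading
element. So the pair is non-compactly causal.

Let $G_1$ be generated by $H$ and the derived group of the identity component
of $G$. The irreducible summands of $V_m$ under $G_1$ correspond to the
orbits of $K\cap G_1$ on $Y$. Each summand is fixed by $\theta$, because
$\theta$ fixes $\fr q$ and the character of $L$.

For $GL(n,\R)$ and $GL(n,\HH)$, the automorphism $\tau\theta$ is conjugation
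by an element of $H$. For $O(p,p)$ and $Sp(p,p)$, the variety $Y$ is a product
of two equal Lagrangian Grassmannians. The involution $\tau$ exchanges them,
and it preserves $\mc L$ and each orbit of $K\cap G_1$. So in all cases every
summand is fixed by $\tau$ as well, and Theorem~\ref{thm:B} applies to
$(G_1,H)$. \qed

\section{Concluding remarks}\label{sec:conc}

\subsection{Further consequences}

Theorem~\ref{thm:B} applies to the complexification $G$ of any simple
Hermitian group $H$, since $\tau\theta$ is then inner. So the conjecture also
fails for $SL(n,\C)\downarrow SU(p,q)$ with $p,q\ge1$, for
$Sp(n,\C)\downarrow Sp(n,\R)$, and for the corresponding pairs of types $E_6$
and $E_7$.

The components of $H$ matter. For $n\ge4$ the conjecture holds for
$O(n,1)\downarrow O(1)\times O(n-1,1)$ by Theorem~\ref{thm:A}. It fails for
$SO_0(n,1)\downarrow SO_0(n-1,1)$ with $L=SO(2)\times SO_0(n-2,1)$, by
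Theorem~\ref{thm:B}. Only the second subgroup preserves the time orientation
of de Sitter space.

The proof of Theorem~\ref{thm:first} also bounds algebraic multiplicities. In
the setting of Theorem~\ref{thm:A}, we have
$\dim\operatorname{Hom}_{\fr h,K_H}(A_{\fr q}(\lambda),W)\le1$ for every
irreducible unitarizable $(\fr h,K_H)$-module $W$. Indeed, two independent
maps would give a surjection onto $W\oplus W$.

\subsection{Remaining cases}

We have not decided all cases of the seven causal families in the last three
rows of Table~\ref{tab}. There the answer depends on $\fr q$. For
$Sp(2k,\R)\downarrow GL(2k,\R)$, the conjecture holds for $L=U(2k)$ by
\cite{Ko08}, and it fails for $L=U(k,k)$ by Theorem~\ref{thm:B}.

Nor does Theorem~\ref{thm:A} cover exceptional groups, complex groups or
tensor products. Our results suggest that the conjecture is true for every
non-causal symmetric pair. By Theorem~\ref{thm:first}, it would be enough to
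verify the finite dimensional condition \eqref{eq:hyp} for those pairs.

\end{document}
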